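# The regular spectrum of almost every quantum Hamiltonian: localization on KAM tori and Poisson statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Berry–Tabor conjecture, including the exponential gap law, for almost every smooth sphere of revolution. We then treat almost every metric on a closed surface of nonzero Euler characteristic, and almost every elliptic Hamiltonian in any dimension. For these systems, every KAM torus carries the full mass of a sequence of eigenfunctions, up to time reversal. The eigenfunctions localized on tori have the density predicted by Percival. Their eigenvalues have Poisson statistics and are asymptotically independent of the rest of the spectrum, as predicted by Berry and Robnik.

## 1. Introduction

Percival [Pe] conjectured that eigenfunctions split into a regular family, localized on invariant tori, and an irregular family, in proportion to phase space volume. Berry and Tabor [BT] conjectured that a generic integrable system has Poisson level statistics. Berry and Robnik [BR] predicted that in a mixed system the regular levels are Poissonian and independent of the others.

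### Previous results

KAM tori carry very accurate quasimodes [C1, La, Po], but these need not resemble eigenfunctions. Using Hassell's variation of a parameter [H], Gomes [G1] showed that almost every member of suitable KAM families fails to be quantum ergodic. Gomes and Hassell [GH] obtained, on surfaces, semiclassical measures with *some positive mass* on *almost every* KAM torus. Yuan and Li [YL] state a positive-mass result in higher dimensions.

Related results for almost every parameter concern the mushroom billiard [G2], an elliptic closed geodesic on a surface [C2], and bouncing-ball modes [LZ].

Poisson *pair* correlation is known for flat tori and related models [Sa, EMM, Mar, KMW]. The $k$-point correlations are known for almost every flat torus of dimension at least $2k$ [V]. Sinai, Major and Minami [Si, Maj, Mi] proved Poisson laws for lattice points near random curves, but their curves are not $C^2$. The recent paper [KMW] records that the Berry–Tabor conjecture has no complete proof in any example.

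### Setting

Let $M$ be a closed connected manifold of dimension $n\ge2$. Give $\Omega=[-1,1]^{\mathbb N}$ the uniform product measure $\mathbb P$. We consider three families of self-adjoint elliptic operators $H_\omega$ on half-densities. They have order $n$, so their mean level spacing is constant.

* **(A)** $H_\omega=\Delta_{g_\omega}^{n/2}\geq 0$, with $g_\omega=\exp(\sum\omega_je_j)\,g_0$. Here $g_0$ is any smooth metric, the real functions $e_j$ have dense span in $C^\infty(M)$, and $\sum\|e_j\|_{C^k}<\infty$ for every $k$.
* **(B)** The same on $M=S^2$, except that $g_0$ and the $e_j$ are invariant under rotation about an axis, and the span is dense in the invariant functions.
* **(C)** $H_\omega=H_0+\sum\omega_jQ_j$, an absolutely convergent series of classical self-adjoint pseudodifferential operators. The principal symbol of $H_\omega$ is positive, and the principal symbols of the $Q_j$ have dense span.

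The perturbations may be arbitrarily small. In (A) and (B) the metrics may be real analytic. We call a model **admissible** if it is (B), (C), or (A) with $n=2$ and $\chi(M)\ne0$.

Let $p=p_\omega$ be the principal symbol. Identify $\Sigma=(T^*M\setminus0)/\mathbb R_+$ with $\{p=1\}$, and let $\Xi$ be the Hamilton field $H_p$ there. Let $L_\omega$ be the projection to $\Sigma$ of $(2\pi)^{-n}1_{p\le1}\,dx\,d\xi$. In (A) and (B), $G$ is the group of order two generated by $\xi\mapsto-\xi$. In (C), $G$ is trivial.

Let $\lambda_j,u_j$ be the eigenvalues and an orthonormal eigenbasis, measurable in $\omega$ and real in (A) and (B). A positive quantization with $\mathrm{Op}(1)=1$ assigns to each unit vector $u$ the probability measure $W_u(b)=\langle \mathrm{Op}(b)u,u\rangle$ on $\Sigma$. Limits of the $W_{u_j}$ are called *semiclassical measures*. They are invariant under $G$ and the flow. The local Weyl law says that $X^{-1}\sum_{\lambda_j\le X}W_{u_j}\to L_\omega$, uniformly in $\omega$.

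A **KAM torus** $\Lambda$ is the image of a smooth embedding $\iota:\mathbb T^n\to\Sigma$ carrying $\alpha\cdot\partial_\theta$ to $\Xi$, where for some $\gamma,\tau>0$ we have $|\alpha\cdot k|\ge\gamma|k|^{-\tau}$ on $\mathbb Z^n\setminus0$. No twist condition or closeness to integrability is assumed.

Let $\mathrm{Reg}_\omega$ be the union of all KAM tori. Let $\mu_\Lambda$ be the $G$-average of Haar measure on $\Lambda$, and put $\mu_z=\mu_\Lambda$ for $z\in\Lambda$. By the KAM theorem, $\mathrm{Reg}_\omega$ has positive measure near any nondegenerate integrable system.

A sequence $(x_i)$ is **Poissonian of intensity $\beta$** if, for $u$ uniform in $[0,X]$, the point process $\sum\delta_{x_i-u}$ converges in law to the Poisson process of intensity $\beta$ as $X\to\infty$.

### Results

**Theorem 1 (Berry–Tabor).** *In model (B), for almost every $\omega$, the Laplace eigenvalues $x_1\le x_2\le\cdots$ with positive angular momentum are Poissonian of intensity $\beta=\mathrm{Area}(g_\omega)/8\pi$. For every $s>0$,*
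$$\frac1N\#\{i\le N:x_{i+1}-x_i>s\}\to e^{-\beta s}.$$

**Theorem 2 (full scarring).** *For almost every $\omega$ the following hold.*

*(a) In an admissible model, $\mu_\Lambda$ is a semiclassical measure for every KAM torus $\Lambda$.*

*(b) In model (C), let $v_i$ be unit vectors with $\|(H_\omega-x_i)v_i\|\le x_i^{-2}$ and $x_i\to\infty$. Then every limit of the $W_{v_i}$ is a semiclassical measure.*

*(c) In model (A), in any dimension, every nonresonant elliptic closed geodesic, taken with both orientations, supports a semiclassical measure.*

**Theorem 3 (Percival and Berry–Robnik).** *In an admissible model there is a set $\mathcal R=\mathcal R(\omega)\subset\mathbb N$ with the following properties.*

*(i) Almost surely, in the weak topologies,*
$$\frac1X\sum_{j\in\mathcal R,\ \lambda_j\le X}\delta_{W_{u_j}}\to\int_{\mathrm{Reg}_\omega}\delta_{\mu_z}\,dL_\omega(z),\qquad \frac1X\sum_{j\notin\mathcal R,\ \lambda_j\le X}W_{u_j}\to L_\omega|_{\Sigma\setminus\mathrm{Reg}_\omega}.$$

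*(ii) If $|G|=2$, then $\mathcal R$ is a disjoint union of pairs $\{j,j'\}$ with $\lambda_j-\lambda_{j'}\to0$. List the eigenvalues indexed by $\mathcal R$ as $(x_i)$, keeping one from each such pair. Almost surely $(x_i)$ is Poissonian of intensity $\beta=L_\omega(\mathrm{Reg}_\omega)/|G|$.*

*(iii) For nonnegative $\varphi,\psi\in C_c^\infty(\mathbb R)$, the following converges to $0$ in probability:*
$$\frac1X\int_0^X e^{-\sum_{j\notin\mathcal R}\psi(\lambda_j-u)}\Big(e^{-\sum_i\varphi(x_i-u)}-e^{-\beta\int(1-e^{-\varphi})}\Big)du.$$

Part (i) says that, outside a set of density zero, each regular eigenfunction lives on a single torus and its time reverse. Part (iii) says that the joint Laplace functional of the two parts of the spectrum factorizes. The pairs in (ii) are Shnirelman's doublets [La, Addendum].

We make no claim about the statistics of the irregular levels, or about any explicitly given metric.

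We use standard semiclassical calculus [Z] throughout. The use of eigenvalue velocities comes from [H, GH]. Section 8 is inspired by the theory of line processes and noninteracting particles [K2].

## 2. Nearly equal eigenvalues have nearly equal velocities

From now on $X$ runs through powers of $2$, and $h=X^{-1/n}$. Fix a smooth nondecreasing $f$ with $f(x)=x$ on $[1/2,3]$, constant on $(-\infty,1/4]$ and on $[4,\infty)$. Put $A=A(\omega)=f(H_\omega/X)$.

This is a semiclassical pseudodifferential operator with principal symbol $f(p)$. Its derivatives in each $\omega_j$ are bounded uniformly in $X$. Put
$$b_j=p^{-1}\partial_{\omega_j}p\in C^\infty(\Sigma),\qquad b_\eta=\sum\eta_jb_j,\qquad V=\mathrm{span}\{b_j\}.$$
If $\|u\|=1$, $E\in[2/3,8/3]$ and $\|(A-E)u\|=o(1)$, then
$$\langle\partial_{\omega_j}A\,u,u\rangle=E\,W_u(b_j)+o(1).\tag{1}$$

**Lemma 1.** *Almost surely, for each $j$ and all large $X$, the following holds. If $u,u'$ are unit vectors in the spectral subspace of $A$ for an interval in $[2/3,8/3]$ of length $X^{-5/2}$, then*
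$$|\langle\partial_{\omega_j}A\,u,u\rangle-\langle\partial_{\omega_j}A\,u',u'\rangle|\le X^{-1/8}.$$

*Proof.* Freeze all coordinates except $s=\omega_j$. Write $w=X^{-5/2}$ and $\sigma=3wX^{1/8}$. Choose $C$ so that $B(s)=A(s)-Cs^2$ satisfies $B''\le0$. Let $F_k(s)$ be the infimum of $\mathrm{Tr}(PB(s))$ over orthogonal projectors $P$ of rank $k$.

The function $F_k$ is concave and $O(k)$-Lipschitz. Hence
$$D_k(s):=2F_k(s)-F_k(s+\sigma)-F_k(s-\sigma)\ge0,\qquad\int_{-1}^1D_k\,ds=O(k\sigma^2).$$

Suppose the assertion fails at $s$, with $u$ giving the smaller value. Let $P_0$ be the spectral projector below the interval, of rank $k-1=O(X)$. Both $P_0+u\otimes u^*$ and $P_0+u'\otimes u'^*$ attain $F_k(s)$ to within $w$. Use the first as a test projector at $s+\sigma$ and the second at $s-\sigma$. Since $B(s\pm\sigma)\le B(s)\pm\sigma B'(s)$,
$$D_k(s)\ge\sigma X^{-1/8}-2w=w.$$
Summing over $k$, the bad set of $s$ has measure $O(X^2\sigma^2/w)=O(X^{-1/4})$. Apply Borel–Cantelli. ∎

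**Proof of Theorem 2(b),(c).** In any model, let $v_i$ be as in (b), and take $X\le x_i<2X$. Then $v_i$ is within $O(X^{-1/2})$ of the spectral subspace of $A$ for the interval of length $X^{-5/2}$ centred at $x_i/X$. Choose a basis eigenfunction $u_{j(i)}$ in this subspace. By Lemma 1 and (1),
$$W_{u_{j(i)}}(b)-W_{v_i}(b)\to0\qquad(b\in V).\tag{2}$$
In (C), $V$ is dense in $C^\infty(\Sigma)$. This proves (b).

In (A), (2) says that the limit measures have the same projection to $M$. A nonresonant elliptic closed geodesic carries quasimodes with error $O(x_i^{-\infty})$ [R]. An invariant measure projecting into that geodesic is supported on its two lifts. This proves (c). ∎

## 3. Perturbations distinguish tori

A KAM torus is minimal, so distinct KAM tori are disjoint. If $|G|=2$, a torus is also disjoint from its reverse. Otherwise $\xi\mapsto-\xi$ would act on it as $\theta\mapsto\theta_0-\theta$, which has a fixed point.

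The pullback of $\xi\,dx$ by $\iota$ is flow-invariant, so it equals $I_0\cdot d\theta$ with $I_0$ constant. Euler's identity gives $\alpha\cdot I_0=n$. We write $y=y(I)\in\mathbb R^{n-1}$ for local coordinates on the space of rays, and $y_0=y(I_0)$. "Flat" means vanishing to infinite order at $y=y_0$.

**Lemma 2.** *There is a homogeneous symplectic embedding $\kappa(\theta,I)$, defined for $I$ in a conic neighbourhood of $I_0$, with $\kappa(\theta,I_0)=\iota(\theta)$ and*
$$p\circ\kappa=K(I)+\text{flat}.$$
*For $(\omega,\iota)$ in a $C^\infty$-compact family with common $\gamma,\tau$, these charts have uniform size and uniform $C^\infty$ bounds.*

*Proof.* Compare $(\Sigma,\xi\,dx)$ with $(\mathbb T^n\times\{\alpha\cdot I=n\},I\cdot d\theta)$. In both, the torus is tangent to the Reeb field and meets the contact planes in Lagrangian subspaces. A choice of Lagrangian complements extends $\iota$ to a diffeomorphism matching the contact forms and their differentials along the torus.

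Gray's theorem corrects this to a contactomorphism without moving the torus. Its symplectization satisfies $p\circ\kappa=(\alpha\cdot I/n)^n+O(|y-y_0|^2)$.

Now compose with the time-one map of a Hamiltonian $F=O(|y-y_0|^2)$, homogeneous of degree one. At each order in $y-y_0$, the $\theta$-dependence is removed by inverting $\alpha\cdot\partial_\theta$ on functions of mean zero. Borel's lemma realizes the resulting series for $F$. Every step is uniform on compact families. ∎

For $b\in C^\infty(\Sigma)$ let $\bar b(y)$ be the $\theta$-mean of $b\circ\kappa$. In the chart, $H_p=\partial K(I)\cdot\partial_\theta+\text{flat}$. Therefore $H_pq$ has flat $\theta$-mean for every smooth $q$. In particular the functionals $b\mapsto\partial_y^\nu\bar b(y_0)$ are flow-invariant distributions. We call their finite linear combinations *jets at $\Lambda$*. Solving order by order also gives a smooth $q$ with
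$$b\circ\kappa=\bar b(y)+H_pq+\text{flat}.\tag{3}$$

**Lemma 3.** *In such a compact family, let $(\omega,\iota)$ and $(\omega,\iota')$ be sufficiently close, with charts $\kappa,\kappa'$. Let $s$ be small, $|y_0-y_0'|\le s$, $|y(I')-y_0'|\le s$ and $|I'|\asymp1$. Then*
$$I\circ\kappa^{-1}\kappa'(\theta',I')=I'+O(s^\infty),\qquad \bar b'(y(I'))=\bar b(y(I'))+O(s^\infty).$$

*Proof.* Assume first that $|y-y_0|=O(s)$, in the chart $\kappa$, on the torus $T'=\kappa'(\mathbb T^n\times\{I'\})$. Let $J(\theta')$ be the restriction of $I\circ\kappa^{-1}$ to $T'$. Then
$$\partial K'(I')\cdot\partial_{\theta'}J=O(s^\infty).$$
The Diophantine condition gives $|\partial K'(I')\cdot k|\ge cs^{1/2}$ for $0<|k|\le s^{-1/(2\tau+2)}$. The higher Fourier modes of $J$ sum to $O(s^\infty)$ by smoothness. So $J$ is constant up to $O(s^\infty)$.

Integrating $\xi\,dx=I\cdot d\theta=I'\cdot d\theta'$ over the basic cycles of $T'$ identifies the constant as $I'$. Averaging (3) over $T'$ gives the second estimate.

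To justify the assumption, apply this argument to $T'=\Lambda'$ with $s$ replaced by $s'=\max_{\Lambda'}|y-y_0|$. It gives $s'\le|y_0-y_0'|+O(s'^2)$. Since $s'$ is small, $s'\le2s$. ∎

Taking $\iota=\iota'$ shows that the Taylor series of $\bar b$ at $y_0$ does not depend on the chart. Since limits of charts are charts, its coefficients are continuous on compact families.

**Lemma 4.** *In an admissible model, let $w$ be a distribution on $\Sigma$ that is invariant under $G$ and the flow and annihilates $V$. If $w$ is a measure, then $w(\Lambda)=0$ for every KAM torus. If $w$ is a finite sum of jets, then $w=0$.*

*Proof.* In (C), $V$ is dense and $w=0$. In (A), $\pi_*w=0$, where $\pi:\Sigma\to M$ is the projection.

In (B), Clairaut's integral is constant on the Lagrangian torus $\Lambda$, so $\Lambda$ is rotation-invariant. Its jets are also invariant, by Lemma 3 applied to small rotations of a chart. We may therefore average $w$ over rotations, and again $\pi_*w=0$.

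The map $\pi|_\Lambda$ has a critical point $z$. Otherwise it would be a covering, forcing $\chi(M)=0$. A conormal vector to $\Lambda$ at $z$ annihilates both $\Xi$ and the fibre of $\pi$.

Let $D$ be a small convex disc about $\pi(z)$. Over $D$, $w$ is the pullback of a distribution $w_0$ on the surface of unoriented geodesic chords. The equation $\pi_*w=0$ says that the adjoint of the X-ray transform annihilates $w_0$.

On a surface without conjugate points, the X-ray transform is an elliptic Fourier integral operator whose canonical relation is the graph of a diffeomorphism [MSU, §3.2]. Its image consists of the covectors whose pullback to $\Sigma$ annihilates the fibre of $\pi$ at some point of the chord. So $\mathrm{WF}(w_0)$ misses these covectors, and $\mathrm{WF}(w)$ misses both conormal directions of $\Lambda$ at $z$. For a cutoff $\psi\ge0$ supported near $z$, with $\psi(z)>0$, we get
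$$w(\psi e^{it(y-y_0)})=O(|t|^{-\infty}).\tag{4}$$

If $w$ is a measure, averaging (4) over $|t|\le T$ and letting $T\to\infty$ gives $w(\psi1_\Lambda)=0$. By invariance $w|_\Lambda$ is a multiple of Haar measure, so it vanishes.

If $w$ equals a nonzero jet near $\Lambda$, the left side of (4) is a polynomial in $t$. Its leading coefficient is a nonzero multiple of $\bar\psi(y_0)>0$, a contradiction. ∎

**Proposition 5.** *In an admissible model the following hold for every $\omega$.*

*(a) Given finitely many KAM tori, distinct modulo $G$, some $b\in V$ has any prescribed finite Taylor polynomials of $\bar b$ at these tori.*

*(b) A probability measure invariant under $G$ and the flow that agrees with $\mu_\Lambda$ on $V$ equals $\mu_\Lambda$.*

*(c) Let $U$ be a neighbourhood of $G\Lambda$ and $\zeta>0$. There are $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near $G\Lambda$, $b\in V$ and $q\in C^\infty(\Sigma)$ with $\|\chi-b-\Xi q\|_\infty<\zeta$.*

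*Proof.* If (a) failed, a nonzero sum of jets would annihilate $V$, and its $G$-average would contradict Lemma 4.

For (b), apply Lemma 4 to the difference of the measures. This shows that $G\Lambda$ has full mass, and unique ergodicity finishes the argument.

For (c), take $G$-invariant cutoffs $\chi_i$ in $U$ whose supports shrink to $G\Lambda$. By Lemma 4, $w(\chi_i)\to0$ for every measure $w$ annihilating $V+\Xi C^\infty$. So $\chi_i\to0$ weakly in $C(\Sigma)/\overline{V+\Xi C^\infty}$. By Mazur's lemma a convex combination is small in norm. ∎

## 4. Compact families of tori

For fixed $\gamma,\tau$, the KAM triples $(\omega,\iota,\alpha)$ form a closed subset of a Polish space. Hence $\{(\omega,z):z\in\mathrm{Reg}_\omega\}$ is analytic, and so measurable. By von Neumann's selection theorem, the measure $dL_\omega\,d\mathbb P$ on it lifts to the space of $(\omega,\iota,\alpha,\theta)$. By tightness, a compact family with common $\gamma,\tau$ captures all but an arbitrarily small part of this measure.

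Cover this family by finitely many small closed pieces. Delete from each piece the tori already represented, modulo $G$ and for the same $\omega$, in an earlier piece. Then shrink the pieces to compact sets, again with arbitrarily small loss. Call the results *patches* and their union $\mathcal T$. They are small enough for Lemma 3 to apply within each patch.

Let $\mathcal T_\omega$ be the set of tori of $\mathcal T$ over $\omega$, and let $\Gamma_\omega$ be the union of their $G$-images. Given $\varepsilon>0$, Markov's inequality and Lusin's theorem let us choose $\mathcal T$ and a compact $\Omega_0$ with
$$\mathbb P(\Omega_0)>1-\varepsilon,\qquad L_\omega(\mathrm{Reg}_\omega\setminus\Gamma_\omega)<\varepsilon\quad(\omega\in\Omega_0),$$
and with $L_\omega(\Gamma_\omega)$ continuous on $\Omega_0$. The measure of the closed $\zeta$-neighbourhood $\Gamma_\omega^\zeta$ is upper semicontinuous in $\omega$. By Dini's theorem,
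$$L_\omega(\Gamma^\zeta_\omega\setminus\Gamma_\omega)\to0\quad\text{as }\zeta\to0,\text{ uniformly on }\Omega_0.\tag{5}$$

For $\Lambda,\Lambda'\in\mathcal T_\omega$, define their distance as $|y_0-y_0'|$ if they lie in one patch, and as $1$ otherwise. By Lemma 3 and compactness, this is comparable to both the least distance and the Hausdorff distance between $G\Lambda$ and $G\Lambda'$.

**Lemma 6.** *Given $k$, there is $d$ with the following property. If $l\le2k$ and $\Lambda_1,\dots,\Lambda_l\in\mathcal T_\omega$ have mutual distances at least $\delta\in(0,1]$, then the map*
$$\mathbb R^d\ni\eta\mapsto\big(\text{value and gradient of }\bar b_\eta\text{ at }\Lambda_i\big)_{i\le l}$$
*has a right inverse of norm $O(\delta^{-2l})$, uniformly in $\omega$ and the tori.*

*Proof.* By Lemma 3 and the uniform bounds, the Taylor series of $\bar b_j$ at the tori of one patch over $\omega$ satisfy Whitney's compatibility conditions. So, up to order $2l$, they are the Taylor series of a single function $\hat b_j$ on $\mathbb R^{n-1}$, uniformly bounded in $C^{2l}$.

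We use Kergin interpolation [Ke]. Given nodes $y_0,\dots,y_N$, it assigns to $F\in C^N$ the polynomial
$$\sum_{i=0}^N\int_{\Delta_i}D^iF(\sigma_0y_0+\dots+\sigma_iy_i)(y-y_0,\dots,y-y_{i-1})\,d\sigma,$$
where $\Delta_i$ is the simplex of volume $1/i!$. This polynomial matches $F$ at the nodes and $\nabla F$ at repeated nodes. When all nodes coincide it is the Taylor polynomial.

By compactness it suffices to treat tuples near a given $(\omega^*,\Lambda_1^*,\dots,\Lambda_l^*)$, in which repetitions are allowed. Group the indices according to equal $\Lambda_i^*$. For each group, take the Kergin interpolant of $\sum\eta_j\hat b_j$ at $2l$ nodes, using each torus of the group at least twice.

The resulting linear map of $\eta$ is close to the map giving the Taylor polynomials of degree $2l-1$ at the distinct $\Lambda_i^*$. For large $d$ the latter is onto, by Proposition 5(a). So our map has a bounded right inverse.

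Finally, values and gradients at $l$ or fewer $\delta$-separated points can be prescribed by a polynomial of degree $2l-1$ and norm $O(\delta^{-2l})$. Use sums of affine functions times $\prod_{j\ne i}|y-y_j|^2$. ∎

## 5. Quasimodes

Fix $\varepsilon$, $\mathcal T$, $k$, and $d$ at least as large as in Lemma 6. Let $\rho=h^a$, where $a>0$ is small in terms of $n,k,d$. Choose $r\asymp\rho^2$ with $2/r\in\mathbb N$. Implied constants may depend on these fixed choices. They are uniform in $X$ and in the boxes and cells defined below.

**Boxes.** Partition $\Omega$ into finitely many boxes. Each is the product of a cube of side $r$ in the first $d$ coordinates and a Borel set in the others. Take these Borel sets of diameter at most $1/X$, and so small that moving within one changes $A$ by at most $X^{-10}$ in norm.

In each box meeting $\Omega_0$, choose $\omega_0\in\Omega_0$. For $\omega$ in the box, let $t\in\mathbb R^d$ be the first $d$ coordinates of $\omega-\omega_0$. Then $A(\omega)=A(\omega_0+t)+O(X^{-10})$.

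Within a box, we give $t$ the probability density $r^{-d}\varpi((t-t_*)/r)$. Here $t_*$ is the centre of the cube, $\varpi\in C_c^\infty((-1,1)^d)$, and $\varpi\ge1/2$ on $[-1/2,1/2]^d$. The true conditional law of $t$ is at most twice this law, so it suffices to bound bad events for the smooth density.

**Cells.** Tile the $y$-space of each patch by cubes of side $\rho$. In every cube containing the direction of a torus of $\mathcal T_{\omega_0}$, choose one such torus $\Lambda_c$. Let $y_c$ be its direction, $\kappa_c$ its chart, and $K_c$ and $\mathbf b_c=(\bar b_1,\dots,\bar b_d)$ the associated functions.

Let $Q_c$ be the concentric cube of side $\rho-\rho^{3/2}$. The *cell* $c$ is the subset $\{y\in Q_c\}$ of $\Sigma$ in the chart $\kappa_c$. By Lemma 3, the cells and their $G$-images are separated by $\gtrsim\rho^{3/2}$. They lie within $O(\rho)$ of $\Gamma_{\omega_0}$, and they cover it once the sides are enlarged to $\rho+\rho^{3/2}$.

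Define $\beta_c\asymp\rho^{n-1}$ by $\mathrm{vol}\{I:y\in Q_c,\ K_c(I)\le E\}=\beta_cE$. By (5),
$$\beta_0:=\sum_c\beta_c=L_{\omega_0}(\Gamma_{\omega_0})/|G|+o(1).\tag{6}$$
The distance between cells means the distance between their tori. The cells within distance $\zeta\in[\rho,1]$ of a given cell have total weight $O(\zeta)$.

Put $D_c=\{I:y\in Q_c,\ 3/4\le K_c(I)\le5/2\}$.

**Proposition 7.** *For each cell there are a translate $\mathbb L_c$ of $h\mathbb Z^n$ and a real function $E_c(I,t)$, depending on $h$ and with uniformly bounded derivatives. For $|t|=O(r)$ and $I$ within $O(\rho)$ of $D_c$,*
$$E_c=K_c(I)+O(r),\qquad\nabla_tE_c=K_c(I)\,\mathbf b_c(y)+O(r),\tag{7}$$
*and these estimates may be differentiated once in $I$.*

*For $m=(c,I)$ with $I\in\mathbb L_c\cap D_c$, put $E_m(t)=E_c(I,t)$. There is a vector $v_m(t)$ with*
$$\|(A(\omega_0+t)-E_m(t))v_m(t)\|=O(X^{-10}).$$
*These vectors, together with their conjugates if $|G|=2$, are orthonormal up to $O(h^\infty)$. The $G$-average of $W_{v_m}$ is $\mu_{\Lambda_c}+o(1)$.*

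*Proof.* As in [C1, Po], $\kappa_c$ is quantized by a microlocally unitary Fourier integral operator $U$. It acts on sections of a flat line bundle over $\mathbb T^n$, with basis $e^{iI\cdot\theta/h}$, $I\in\mathbb L_c$. The left symbol of $U^*A(\omega_0+t)U$ is smooth in $(t,h)$, and near $D_c$ it equals $K_c+\text{flat}$ at $t=h=0$.

Work modulo flat terms, and let $\mathfrak m$ be the ideal generated by $t$ and $h$. Suppose the symbol is a real function of $(I,t,h)$ plus a remainder in $\mathfrak m^l$, $l\ge1$. By self-adjointness the remainder is real modulo $\mathfrak m^{l+1}$.

Let $B$ be self-adjoint with symbol in $\mathfrak m^l$. Conjugation by $e^{iB/h}$ changes the symbol by $\pm\partial K_c\cdot\partial_\theta B$ modulo $\mathfrak m^{l+1}$. As in (3), we can choose $B$ so that the remainder is replaced by its $\theta$-mean, modulo $\mathfrak m^{l+1}$.

After $N$ steps the symbol is $E_c(I,t)+O((|t|+h)^N)+\text{flat}$. The first step gives (7). Let $v_m$ be the image of the normalized $e^{iI\cdot\theta/h}$ under the conjugating operators. Its error is $O(r^N)+O(\rho^\infty)$, which is $O(X^{-10})$ for large $N$.

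Within one cell the vectors are orthonormal up to $O(h^\infty)$. The conjugations move points by $O(r)$. So $v_m$ is microlocalized within $o(\rho^{3/2})$ of $\kappa_c(\mathbb T^n\times\{I\})$, by Egorov's theorem at scales larger than $h^{1/3}$. This gives the remaining orthogonality and the statement about $W_{v_m}$. ∎

**Proof of Theorem 2(a).** Apply this construction to a single torus, with $t=0$. After a spectral cutoff it gives quasimodes of $H_\omega$ with error $O(X^{-9})$. Now use (2) and Proposition 5(b). The exceptional null set is that of Lemma 1, so it does not depend on the torus. ∎

Call $x_m=XE_m(t)$ the *regular levels*. Counting lattice points gives, for intervals $J\subset[1,2]$,
$$\#\{m:x_m\in XJ\}=X(\beta_0|J|+o(1)).\tag{8}$$

Orthonormalize the $O(X)$ quasimodes. Let $\tilde A$ have them as exact eigenvectors, with eigenvalues $E_m$, and equal the compression of $A$ on their orthogonal complement. Then $\|A-\tilde A\|=O(X^{-9})$.

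By min–max, the spectrum of $H_\omega$ near $[X,2X]$ is matched, to within $O(X^{-8})$, with the union of two families:

* the regular levels, each repeated $|G|$ times;
* the *residual levels* $z_j$, which are the eigenvalues of $X\tilde A$ on the complement, with orthonormal eigenvectors $w_j$.

## 6. The regular levels are Poissonian

Fix a box. Expectations refer to $t$. Fix $R$, and say that $m$ is *near* $u\in[X,2X]$ if $|x_m-u|\le R$. The letters $B,B_i$ denote fixed finite unions of intervals in $[-R,R]$. Let $N(\cdot)$ count regular levels, and let $N_c(\cdot)$ count those of the cell $c$. The distance between two indices $m,m'$ is the distance between their cells. Put
$$\delta_1=\rho^{1/(10k)},\qquad\delta=\delta_1^{1/(2k(k+1)+1)}.$$

We use the following elementary fact twice. Let $\Phi$ map the ball $|t|\le Cr$ to $\mathbb R^l$. Suppose $d\Phi$ is within $o(\sigma)$ of a constant matrix with a right inverse of norm $O(1/\sigma)$. Adjoining the orthogonal projection onto the kernel of that matrix makes $\Phi$ a diffeomorphism onto its image. Changing variables,
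$$\Phi(t)\text{ has a density bounded by }O((\sigma r)^{-l}).\tag{9}$$

**Lemma 8.** *If $l\le2k$, the cells $c_1,\dots,c_l$ are $\delta_1$-separated, and $u_i\in[X,2X]$, then*
$$\mathbb E\prod_iN_{c_i}(u_i+B_i)=\Big(\prod_i|B_i|+O(\rho)\Big)\prod_i\beta_{c_i}.$$

*Proof.* For $I_i\in D_{c_i}$, let $P(I_1,\dots,I_l)$ be the probability that $XE_{c_i}(I_i,t)\in u_i+B_i$ for all $i$.

By (7), the differential of $t\mapsto(E_{c_i}(I_i,t))_i$ is within $O(\rho)$ of the matrix with rows $K_{c_i}(I_i)\mathbf b_{c_i}(y_{c_i})$. By Lemma 6, (9) applies with $\sigma=\delta_1^{4k}=\rho^{2/5}$. Since $\varpi$ is smooth and compactly supported, we can differentiate the change-of-variables formula in the $I_i$. This gives
$$|P|+|\nabla P|=O(X^{-l}\rho^{-C}),$$
with $C$ depending only on $k$ and $d$.

The expectation in the lemma is the sum of $P$ over a lattice of mesh $h$ and covolume $X^{-l}$. It therefore equals $X^l\int P+O(h\rho^{-C})$. For small $a$ the error is $O(\rho\prod\beta_{c_i})$.

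By Fubini, $X^l\int P$ is the expectation of
$$\prod_iX\,\mathrm{vol}\{I\in D_{c_i}:XE_{c_i}(I,t)\in u_i+B_i\}.$$
Along each ray, $dE_c/dK_c=1+O(r)$. So the $i$-th factor is $\beta_{c_i}|B_i|(1+O(r))$. ∎

**Lemma 9.** *Let $l\le k$ and let $c_1,\dots,c_l$ be $\delta$-separated. Count the tuples $(m_1,\dots,m_l,m')$, all near $u$, with $m_i$ in $c_i$, $m'\ne m_1$, and $m'$ within distance $\delta_1$ of $m_1$. Their expected number is $O(\delta)\prod\beta_{c_i}$.*

*Proof.* Consider a tuple that occurs for some $t$. By (7), $K_{c_i}(I_i)=u/X+O(r)$. So there are $O(Xr\beta_{c_i})$ choices of $m_i$.

Write $m_1=(c,I)$ and $m'=(c',I')$, with directions $y,y'$, and put $D=|y'-y|$. We claim that $D\gtrsim h$ and that, for all $|t|=O(r)$,
$$\nabla_t(E_{m'}-E_{m_1})=\frac uX\,d\mathbf b_c(y_c)(y'-y)+O(\delta_1D).\tag{10}$$

If $c'\ne c$, then $D\ge\rho^{3/2}$, so the errors $O(r)$ in (7) are $O(\rho^{1/2}D)$. Lemma 3 replaces $\mathbf b_{c'}(y')$ by $\mathbf b_c(y')$, and Taylor's formula gives (10).

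If $c'=c$, use that the radial derivative of $E_c$ is $\asymp1$. This gives $h\le|I'-I|=O(D+1/X)$. Since $1/X\le h^2$, we have $D\asymp|I'-I|$. The differentiated form of (7) now gives $K_c(I')-K_c(I)=O(rD)$, and then (10).

Apply (9) to $\big(E_{m_1},\dots,E_{m_l},(E_{m'}-E_{m_1})/D\big)$. By (10) and Lemma 6 we may take $\sigma=\delta^{2k}$. The probability of the tuple is therefore
$$O\big(\delta^{-2k(k+1)}(Xr)^{-l}(XrD)^{-1}\big).$$

Equation (10) also forces $E_{m'}(0)-E_{m_1}(0)=O(rD)$. In each cell this confines $I'$ to a layer of thickness $O(rD)$ about a smooth hypersurface transverse to the rays. Given $m_1$, there are thus $O((D/h)^{n-1}(1+rD/h))$ choices of $m'$ in a dyadic range of $D$. Finally,
$$\sum_{\substack{D\text{ dyadic}\\ h\lesssim D\lesssim\delta_1}}\frac{(D/h)^{n-1}(1+rD/h)}{XrD}=\sum_D\Big(\frac hrD^{n-2}+D^{n-1}\Big)=O(\delta_1).$$
Multiplying these bounds proves the lemma. ∎

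Summing the two lemmas over cells gives
$$\mathbb EN(u+B)=\beta_0|B|+O(\delta),\qquad\mathrm{Var}\,N(u+B)=\beta_0|B|+O(\delta),\tag{11}$$
$$\mathbb E\,\#\{m\ne m'\text{ near }u,\text{ at distance}\le\zeta\}\le C_R\zeta+O(\delta),\tag{12}$$
where $C_R$ does not depend on $d$.

**Proposition 10.** *Let $J\subset[1,2]$ be an interval. There is $c>0$ such that, with probability $1-O(h^c)$, the proportion of $u\in XJ$ with $N(u+B)=0$ differs from $e^{-\beta_0|B|}$ by at most $2(\beta_0|B|)^k/k!+o(1)$.*

*Proof.* For $1\le l\le k$, let $S_l(u)$ count the ordered $\delta$-separated $l$-tuples with levels in $u+B$. Put $s_l=(\beta_0|B|)^l$, and let $N_u$ count the levels near $u$. Lemma 8 gives $\mathbb ES_l=s_l+O(\delta)$.

We also have $\mathbb E(S_lN_u)=O(1)$. Indeed, the extra index either belongs to the tuple, or is another index within $\delta_1$ of it (Lemma 9), or is $\delta_1$-separated from it (Lemma 8).

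Put $T=\delta^{-1/(2k)}$. Call $u$ *good* if $N_u\le T$ and the indices near $u$ are $\delta$-separated. Let $\tilde S_l=S_l1_{\rm good}$. By (11) and (12), $u$ is bad with probability $O(1/T)$, and
$$\mathbb E(S_l-\tilde S_l)=O(1/T+T^k\delta)=O(1/T).$$

The product $\tilde S_l(u)\tilde S_l(u')$ is at most $T^{2k}$. It counts only $\delta_1$-separated $2l$-tuples, unless an index near $u$ is within $\delta_1$ of an index near $u'$.

There are $O(X^2\delta_1)$ pairs of indices within distance $\delta_1$, including equal ones. So for every $t$ this exception concerns a proportion $O(\delta_1)$ of the pairs $(u,u')$. By Lemma 8, the average of $\tilde S_l$ over $XJ$ has second moment at most $s_l^2+O(\rho+T^{2k}\delta_1)$. Its mean square deviation from $s_l$ is therefore $O(1/T)$.

For good $u$, $S_l$ is the $l$-th falling factorial of $N(u+B)$. Bonferroni's inequality, with $S_0=1$, gives
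$$\Big|1_{N(u+B)=0}-\sum_{l<k}\frac{(-1)^lS_l}{l!}\Big|\le\frac{S_k}{k!}.$$
Average over good $u$ and apply Chebyshev's inequality. ∎

## 7. Proofs of Theorem 3(i),(ii) and Theorem 1

### Theorem 3(i),(ii)

For $\omega\in\Omega_0$, let $\mathcal R_X$ index the eigenvalues in $[X,2X)$ that are matched with regular levels. Discard the $o(X)$ pairs that straddle an endpoint.

Let $\omega\in\Omega_0$ satisfy Lemma 1, and let $j\in\mathcal R_X$ be matched with $m=(c,I)$. Lemma 1 and (1) give $W_{u_j}(b)-\mu_{\Lambda_c}(b)\to0$ for each $b\in V$, uniformly in $j$.

As $X\to\infty$, the base points $\omega_0$ tend to $\omega$. So all limits of the tori $\Lambda_c$ belong to $\mathcal T_\omega$. By Proposition 5(b), all limits of these $W_{u_j}$ have the form $\mu_\Lambda$ with $\Lambda\in\mathcal T_\omega$. We claim that
$$\frac1{X|J|}\sum_{j\in\mathcal R_X,\ \lambda_j\in XJ}\delta_{W_{u_j}}\to\int_{\Gamma_\omega}\delta_{\mu_z}\,dL_\omega(z).\tag{13}$$

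Any limit has mass $L_\omega(\Gamma_\omega)$, by (6) and (8). Its barycentre is supported on $\Gamma_\omega$, and is at most $L_\omega$ by the local Weyl law. So the barycentre equals $L_\omega|_{\Gamma_\omega}$. Distinct $\mu_\Lambda$ have disjoint supports, so the barycentre determines the limit. This proves (13).

The failure probabilities in Proposition 10 are uniform over boxes and summable over dyadic $X$. So its conclusion holds eventually, for almost every $\omega\in\Omega_0$. Replacing the $x_m$ by the matched eigenvalues changes the proportions by $o(1)$. Also $|\beta_0-\beta|\le\varepsilon+o(1)$.

Now enumerate the pairs $(B,J)$ with rational endpoints. At stage $i$, take $\varepsilon=2^{-i}$, and take $k$ so large that $(\beta_0|B|)^k/k!<2^{-i}$ for the first $i$ pairs. By Egorov's theorem there is a deterministic $X_i$ beyond which all the $o(1)$ errors for these pairs are below $2^{-i}$, off a set of probability $2^{1-i}$.

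Take the $X_i$ increasing to infinity, and form $\mathcal R$ from the stage-$i$ sets $\mathcal R_X$ for $X_i\le X<X_{i+1}$. By Borel–Cantelli, almost surely (13) holds with $\mathrm{Reg}_\omega$ in place of $\Gamma_\omega$, and the proportion of empty windows tends to $e^{-\beta|B|}$.

Any long initial interval is, up to a small relative error, a union of boundedly many sets $XJ$ with $J$ in a finite list. This gives the first limit in (i). The second follows by subtraction from the local Weyl law.

For (ii) we use Kallenberg's criterion [K1, Theorem 4.7]. It says that point processes converge to the Poisson process of intensity $\beta$ if, for all finite unions $B$ of rational intervals, the mean count in $B$ tends to $\beta|B|$ and the probability that $B$ is empty tends to $e^{-\beta|B|}$. The first condition follows from (i), and we have just proved the second. ∎

### Theorem 1

We first show that in (B) the set $\mathrm{Reg}_\omega$ almost surely has full measure. Write $g_\omega=F(x)(dx^2+d\vartheta^2)$, with $x\in\mathbb R$ and $F\to0$ at $\pm\infty$. Let $\eta$ be the angular momentum.

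By Sard's theorem, for almost every $\eta$ each component $W$ of $\{F>\eta^2\}$ has simple endpoints. Such a component carries a Liouville torus with rotation number
$$\Theta=\frac1\pi\int_W\frac{|\eta|\,dx}{\sqrt{F-\eta^2}}.$$
This is a KAM torus whenever $\Theta$ is Diophantine.

Where the endpoints are simple, $\Theta$ depends smoothly on $F$. Its derivative along a nonnegative bump inside $W$ is negative. By density of the span of the $e_j$, some $\partial_{\omega_j}\Theta$ is nonzero. Non-Diophantine numbers form a null set, so by Fubini $\Theta$ is Diophantine for almost every $(\omega,x,\eta)$.

Thus $\mathcal R$ has density one and $\beta=\mathrm{Area}/8\pi$. The spectrum up to $X$ consists of two copies of the sequence in Theorem 1, together with $O(\sqrt X)$ eigenvalues of angular momentum zero. So that sequence has the same density and the same limiting probabilities of empty windows as the sequence in Theorem 3(ii). By Kallenberg's criterion it is Poissonian.

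Taking $B=[0,s]$ gives
$$\frac1X\sum_{x_i\le X}(x_{i+1}-x_i-s)_+\to e^{-\beta s}.$$
The left side is convex in $s$, so its derivatives converge as well. This is the gap law. ∎

## 8. Proof of Theorem 3(iii)

The idea is that a tiny change of $t$ moves one regular level while almost fixing all its neighbours in the spectrum.

Fix $\varepsilon$, $\mathcal T$, a compact interval $J\subset(1,2)$, and $R$ with $\varphi,\psi$ supported in $(-R,R)$. Let $S>R$ be large and $\zeta>0$ small.

By Proposition 5(c) and compactness, there is a finite list of triples $(\chi,\eta,q)$ with the following property. For each $(\omega,\Lambda)$ in $\mathcal T$, one of them has $\chi=1$ near $G\Lambda$, has $\chi$ supported within $\zeta$ of $G\Lambda$, and satisfies
$$0\le\chi\le1,\qquad\|\chi-b_\eta-\Xi q\|_\infty<\zeta.\tag{14}$$

Run §§5–6 with $k=1$, and with $d$ so large that all these $\eta$ lie in $\mathbb R^d$. In this section constants do not depend on $\zeta$ or $d$. We write $o_*(1)$ for a quantity that tends to zero when first $X\to\infty$ and then $\zeta\to0$, uniformly over boxes, with $S$ fixed.

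**Residual levels hardly move.** Let $\chi_*$ be a cutoff equal to $1$ on $\Gamma_{\omega_0}^\zeta$ and supported in $\Gamma_{\omega_0}^{2\zeta}$. Subtract the contribution of the quasimodes from the local Weyl law. By (5) and (6),
$$\frac1X\sum_{z_j\in[X,2X]}W_{w_j}(\chi_*)=o_*(1).\tag{15}$$

Define
$$Z(u)=\mathrm{Tr}\,\psi(XA-u)-|G|\sum_m\psi(x_m-u)=\sum_j\psi(z_j-u)+o(1).$$
The first expression is smooth in $t$, and the approximation may be differentiated in $u$. The derivative of the trace in the direction $\eta/X$ is $\mathrm{Tr}(\psi'(XA-u)\partial_\eta A)$.

Replace $A$ by $\tilde A$ inside $\psi'$, at a cost $o(1)$, and evaluate in the eigenbasis of $\tilde A$. By (1) and (7), the regular terms cancel the derivative of the subtracted sum, up to $o(1)$ each. Since $W_{w_j}(\Xi q)=o(1)$, (14) gives
$$|\partial_{\eta/X}Z(u)|\le C\sum_{|z_j-u|\le R}\big(W_{w_j}(\chi_*)+\zeta\big)+o(1)(1+N_u).\tag{16}$$

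**Moving one level.** For $\theta\in[0,1]$ put
$$F(u)=\exp\Big(-Z(u)-\theta\sum_m\varphi(x_m-u)\Big).$$
Let $F_m$ be the same expression with the term $\varphi(x_m-u)$ omitted. Both are at most $2$. Write $K_m=K_c(I)$ for $m=(c,I)$, and put
$$Y(s)=\frac1X\sum_{K_m\in J}F_m(x_m+s).$$
We claim that, uniformly in $|s|\le S$ and $\theta$,
$$\mathbb E\,|Y(s)-Y(0)|^2=o_*(1).\tag{17}$$

Take $m,m'$ with $K_m,K_{m'}\in J$, and $s'\in\{0,s\}$. Take the triple belonging to the torus of $m$, and move along
$$t_\sigma=t+\frac{\sigma\eta}{XK_m},\qquad\sigma\text{ between }0\text{ and }s.$$
Write $m''\sim m$ if their distance is at most $C\zeta$. By (7) and (14), all regular levels have bounded speed. The level $x_m$ has speed $1+O(\zeta)$, and $x_{m''}$ has speed $O(\zeta)$ unless $m''\sim m$.

Put $R'=R+S$ and
$$D_{m,m'}=\zeta+\sum_{|z_j-x_{m'}|\le R'}\big(W_{w_j}(\chi_*)+\zeta\big)+\sum_{\substack{m''\ne m'\\|x_{m''}-x_{m'}|\le R'}}\big(\zeta+1_{m''\sim m}\big).$$
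By (16), for large $X$ and $m'\not\sim m$, we have along the path
$$\Big|\frac d{d\sigma}F_m(x_m+s-\sigma)\Big|\le CD_{m,m},\qquad\Big|\frac d{d\sigma}F_{m'}(x_{m'}+s')\Big|\le CD_{m,m'}.\tag{18}$$

We integrate over $(m,m',t)$ against the finite measure $X^{-2}\sum_{m,m'}\mathbb E$. Fix a large $T$ and discard three sets.

* The set where $m'\sim m$. It has measure $O(\zeta)$.
* The set where $\varpi((t-t_*)/r)<X^{-1/2}$. It has measure $o(1)$. Off this set, the density at $t$ is at most twice the density at $t_\sigma$.
* The set where more than $T$ regular levels lie within $CR'$ of $x_m$ or of $x_{m'}$. By (11), integrated in $u$, it has measure at most $C_S/T+o(1)$.

On the remaining set, $m$ and $m'$ stay *uncrowded* along the path, meaning that each has at most $T$ regular levels within $2R'$. A residual level is within $R'$ of at most $T$ uncrowded levels.

For fixed $m$ and $\sigma$, change variables from $t$ to $t_\sigma$. By (15) and Weyl's law, the residual sums in (18) then contribute $T\,o_*(1)$. The regular sum in $D_{m,m}$ contributes $o_*(1)$, by (11) and (12) integrated in $u$. The regular sum in $D_{m,m'}$ does too, by (11) and the fact that only $O(\zeta X)$ indices $m$ satisfy $m\sim m''$ for a given $m''$.

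Since $T$ is arbitrary, we may replace $F_m(x_m+s)F_{m'}(x_{m'}+s')$ at $t$ by $F_m(x_m)F_{m'}(x_{m'}+s')$ at $t_s$, with total error $o_*(1)$. The laws of $t$ and $t_s$ differ by $o(1)$ in total variation. Hence
$$\mathbb E\,Y(s)Y(s')=\mathbb E\,Y(0)Y(s')+o_*(1).$$
Subtracting the cases $s'=s$ and $s'=0$ proves (17).

**A differential equation.** Put $g(\theta)=X^{-1}\int_{XJ}F(u)\,du$. Differentiating and substituting $u=x_m+s$ gives
$$g'(\theta)=-\int\varphi(-s)e^{-\theta\varphi(-s)}Y(s)\,ds+o(1).$$
By (17) we may replace $Y(s)$, with error $o_*(1)$ in $L^1$, by
$$\frac1S\int_0^SY(s)\,ds=\frac1X\int_{XJ}F(u)\frac{N(u+[-S,0])}S\,du+O(R/S)+o(1).$$
By (11), this is $\beta_0g(\theta)+O(S^{-1/2})+o(1)$ in $L^1$. Therefore
$$g'(\theta)=-\beta_0\Big(\int\varphi e^{-\theta\varphi}\Big)g(\theta)+O(S^{-1/2})+o_*(1)$$
in $L^1$. Integrating over $\theta\in[0,1]$,
$$\mathbb E\,\Big|g(1)-e^{-\beta_0\int(1-e^{-\varphi})}g(0)\Big|\le CS^{-1/2}+o_*(1).\tag{19}$$

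**Conclusion.** It remains to compare the sets $\mathcal R_X$ of this construction with $\mathcal R$, for almost every $\omega\in\Omega_0$.

By (13), the eigenfunctions indexed by $\mathcal R_X$ concentrate on the compact set $\Gamma_\omega$. The second limit in (i) gives this set no mass, so $\#(\mathcal R_X\setminus\mathcal R)=o(X)$. Comparing cardinalities, the two sets differ in $[X,2X)$ by at most $(\varepsilon+o(1))X$ indices.

Each index affects the integrand in (iii) on a set of $u$ of length at most $2R$, and $|\beta_0-\beta|\le\varepsilon+o(1)$. So by (19) the expression in (iii), with the integral restricted to $XJ$, has $L^1(\Omega)$ norm at most $O(\varepsilon)+CS^{-1/2}+o_*(1)$.

Let $X\to\infty$, $\zeta\to0$, $S\to\infty$ and $\varepsilon\to0$, in that order. Combining the intervals $XJ$ as in §7 proves (iii). ∎
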